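\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\calO}{\mathcal O}
\newcommand{\calK}{\mathcal K}
\newcommand{\calJ}{\mathcal J}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\title[Semipositive anticanonical bundles]{Compact K\"ahler manifolds with semipositive anticanonical bundle: complements and the classification of threefolds}
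\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold with nonnegative Ricci curvature, of any dimension, has a finitely generated anticanonical ring and underlies a log canonical Calabi--Yau pair. We then classify the compact K\"ahler threefolds that admit a K\"ahler metric with nonnegative Ricci curvature.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Nonnegative Ricci curvature and Calabi--Yau pairs}
Let $X$ be a compact K\"ahler manifold. A line bundle on $X$ is \emph{semipositive} if it has a smooth Hermitian metric with nonnegative curvature. By Yau's solution of the Calabi conjecture, $X$ carries a K\"ahler metric with nonnegative Ricci curvature precisely when $-K_X$ is semipositive. The problem is to recognize these manifolds from their complex geometry. The structure theorems of \cite{DPS96,CDP} reduce it to the rationally connected case.

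For surfaces the problem was recently solved by Chen--Filip--Sun--Tosatti--Zhang \cite{CFSTZ}, building on work of Koike \cite{Koike}. In their list, a rational surface with $-K_X$ semipositive but not semiample always has a smooth or nodal anticanonical curve. Our first theorem extends this restriction to all dimensions. An \emph{lc complement} of $X$ is a $\Q$-divisor $\Delta=\frac1mD$, with $m\geq1$ and $D\in|-mK_X|$, such that $(X,\Delta)$ is log canonical (lc).

\begin{theorem}\label{thm:complement}
Let $X$ be a compact K\"ahler manifold with $-K_X$ semipositive. Then $X$ has an lc complement, and the ring $\bigoplus_{m\geq0}H^0(X,-mK_X)$ is finitely generated.
\end{theorem}

The existence of even one nonzero section of a multiple of $-K_X$ was established only recently, for projective $X$, in preprints of OpenAI \cite{OA1,OA2}; see also \cite{OA3} for a result on vanishing orders. Theorem \ref{thm:complement} is sharp in two ways. One cannot replace lc by klt, because of the blowup of $\PP^2$ at nine very general points. Nor can one replace semipositive by nef, because of the blowup at nine general points of a cuspidal cubic.

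\subsection{Threefolds}
A connected nodal curve $C$ with trivial dualizing sheaf is either a smooth elliptic curve or a \emph{cycle} of rational curves. For a cycle, $\Pic^0(C)\simeq\C^*$ is the group of line bundles of degree zero on each component. The number attached to such a bundle, well defined up to inversion, is its \emph{period}. A line bundle is \emph{unitary flat} if it has locally constant transition functions of modulus one. Every element of $\Pic^0(C)$ is unitary flat when $C$ is smooth. On a cycle this holds exactly for the periods of modulus one.

By a \emph{flop} we mean a diagram $X\to\overline X\leftarrow X^+$ of small birational morphisms of projective threefolds, with $X$ and $X^+$ smooth and $K_{\overline X}$ Cartier.

\begin{theorem}\label{thm:threefolds}
The anticanonical bundle of a compact K\"ahler threefold $X$ is semipositive if and only if $X$ belongs to one of the following four disjoint classes.
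\begin{enumerate}
\item[\textup{(A)}] $-K_X$ is semiample.
\item[\textup{(B)}] $X$ is rationally connected and $-K_X\sim2F$. Here $F$ moves in a pencil whose base scheme is a connected nodal curve $C$, and $\calO_C(F)$ is unitary flat and non-torsion.
\item[\textup{(C)}] $X$ is rationally connected, and after finitely many flops there are a fibration $f:X\to\PP^1$ with fiber $F$ and an effective divisor $E$ with $-K_X\sim E+2F$. Every fiber of $f|_E$ is a connected nodal curve, and
\[
 \calO_E(-K_X)\simeq N\otimes f^*\calO(a),\qquad a\geq0,
\]
where $N$ is unitary flat and is non-torsion on every fiber.
\item[\textup{(D)}] $X$ has a finite \'etale cover $(\C^q\times W)/\Lambda$. The lattice $\Lambda$ acts on $\C^q$ by translations, and on $W$ through a homomorphism $\rho$ to a compact torus in $\Aut(W)$. The manifold $W$ is $\PP^1$ or a rational surface with $-K_W$ semipositive, and either $\rho$ has infinite image or $-K_W$ is not semiample.
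\end{enumerate}
\end{theorem}

The surfaces $W$ in (D) are those of \cite[Theorem 1.3]{CFSTZ}. As in that theorem, the semiample case is not subdivided, and no Diophantine condition occurs.

\begin{remark}
Rationally connected threefolds with $-K_X$ nef but not semiample were studied by Bauer--Peternell \cite{BP} and Xie \cite{Xie1,Xie2}. Theorem \ref{thm:threefolds} decides which of them have nonnegative Ricci curvature. For an example of (B), blow up $\PP^3$ at eight very general points of a smooth intersection of two quadrics. Blowing up the curve $C$ as well gives an example of (C) with $a=1$. The product of $\PP^1$ with a very general nine-point blowup of $\PP^2$ has $a=2$. When $C$ is smooth, semipositivity in case (B) also follows from a recent theorem of Koike--Takakura \cite{KT}.
\end{remark}

\subsection{Application: a criterion}
The two theorems lead to a test that does not refer to a list.

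\begin{theorem}\label{thm:criterion}
Let $X$ be a compact K\"ahler manifold. If $-K_X$ is semipositive, then:
\begin{enumerate}
\item[\textup{(a)}] $-K_X$ is nef;
\item[\textup{(b)}] $X$ has an lc complement;
\item[\textup{(c)}] for every morphism $g:C\to X$ from a cycle with $g^*K_X\in\Pic^0(C)$, the period of $g^*K_X$ has modulus one.
\end{enumerate}
The converse holds if the general fiber of the maximal rationally connected fibration of $X$ has dimension at most three. In particular it holds when $\dim X\leq3$, and for all fourfolds that are not rationally connected.
\end{theorem}

We do not know whether the converse holds for rationally connected manifolds of dimension at least four.

\subsection{Sketch of the proof}
Let $X$ be rationally connected with $L=-K_X$ semipositive. The rational functions whose poles are numerically dominated by a multiple of $L$ form a field. On a birational model this field defines a fibration $f$, and we obtain a decomposition $L\sim_\Q f^*P+G$ with $G$ effective. Positivity of direct images shows that $P$ is semiample, which gives finite generation.

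The key observation is that $G$ is a fixed part for all holomorphic forms with values in $mL$, and not only for sections. By the hard Lefschetz theorem, all the cohomology of $mL$ then restricts to zero on the base locus when $m$ is large. If the general pluri-anticanonical divisor had log canonical threshold less than one, an injectivity theorem would produce a subscheme of the base locus with Euler characteristic one, from which all cohomology lifts. These two facts are incompatible.

For threefolds, log canonicity and the canonical bundle formula force the shapes (B) and (C). In the other direction, the metric is built from sections of a flat twist of $L$ near the base locus. Such sections exist formally, and small divisors stand in the way of their convergence. The surface theorem gives convergence on the general member of a pencil. We show that, on a projective manifold, this spreads to the entire base locus, including its singular points and the special members.

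\subsection{Relation to earlier methods}
Turning twisted forms into divisors by taking determinants is a method of Demailly--Peternell--Schneider \cite{DPS01} and Lazi\'c--Peternell \cite{LP}. It was applied to $-K_X$ in \cite{LMPTX}. Sections \ref{sec:forms} and \ref{sec:moving} reprove the nonvanishing theorem of \cite{OA1} on the way to finite generation. We do not use \cite{OA1,OA2,OA3}, but we claim no priority over them for the idea of descending to the base of a fibration. The passage from injectivity to extension in Section \ref{sec:lc} is standard, and the twisting of valuations there is as in \cite{Li}. Proposition \ref{prop:convergence} is a global form of the theorems of Hartogs and Lelong \cite{Lelong} on series that converge along lines. An argument of that kind is used in \cite{KT} for smooth complete intersections.

\section{Twisted forms and the fixed part}\label{sec:forms}

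In this section and the next, $X$ is a rationally connected projective manifold of dimension $n$, and $L=-K_X$ has a smooth metric $e^{-\phi}$ with $dd^c\phi\geq0$. Line bundles are often written additively. We use the following known results.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item Let $\omega$ be a K\"ahler form. For $m,q\geq0$, cup product with $[\omega]^q$ maps $H^0(X,\Omega^{n-q}_X\otimes(m+1)L)$ onto $H^q(X,mL)$.
\item If a line bundle $M$ has a nonzero map to a tensor power of $\Omega^1_X$, then $-M$ is pseudoeffective.
\item Let $M$ be a line bundle with a singular metric of curvature at least $\epsilon\,dd^c\phi$, where $\epsilon>0$, and let $\calJ$ be its multiplier ideal. For $j\geq1$ and all $q$, multiplication by a nonzero section of $jL$ is injective on $H^q(X,\calO(K_X+M)\otimes\calJ)$.
\end{enumerate}
\end{proposition}

Part (1) is the hard Lefschetz theorem \cite{DPS01}. Part (2) follows from \cite[Theorem 1.4]{Ou}; see \cite[\S4]{LMPTX}. Part (3) is a case of \cite[Theorem A]{FM}.

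\subsection{Subordinate divisors}
Call a $\Q$-divisor $D$ on $X$ \emph{subordinate} if $kL-D$ is pseudoeffective for some $k>0$. This property is preserved by sums, by linear equivalence, and by decreasing $D$. Let $\calK\subset\C(X)$ consist of the rational functions with subordinate polar divisor.

Since the zeros and poles of a function are linearly equivalent, $\calK$ is a field. The poles of a root of a monic polynomial are bounded by the sum of the poles of the coefficients. Hence $\calK$ is algebraically closed in $\C(X)$. By \cite{AK} there is a diagram of projective varieties
\[
 X\xleftarrow{\ \pi\ }Y\xrightarrow{\ f\ }Z
\]
in which $\pi$ is birational, $Z$ is smooth with function field $\calK$, $f$ is equidimensional, and $Y$ has toroidal, hence rational, singularities. The variety $Z$ may be a point. Write $K_Y=\pi^*K_X+R$ with $R$ effective and exceptional.

Suppose that $\dim Z>0$, and let $H$ be a general very ample divisor on $Z$. Then $\pi_*f^*H$ is the polar divisor of an element of $\calK$, so it is subordinate. It follows that $\pi_*f^*D$ is subordinate for every divisor $D$ on $Z$. Since $f^*H$ has no $\pi$-exceptional component, $f^*H\leq\pi^*\pi_*f^*H$. Therefore
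\begin{equation}\label{eq:dominate}
 k\pi^*L-f^*H\quad\text{is pseudoeffective for some }k>0.
\end{equation}

\begin{lemma}\label{lem:forms}
There are an effective subordinate divisor $D_0$ and finitely many forms $\beta_i\in H^0(X,\Omega_X^{p_i}\otimes m_iL)$ with the following properties. Let $\Gamma_m$ be the space of rational sections $\gamma$ of $mL$ with $\Div\gamma\geq-D_0$.
\begin{enumerate}
\item For $m\geq0$, every $\alpha\in H^0(X,\Omega_X^p\otimes mL)$ is a sum $\sum\gamma_i\beta_i$ with $\gamma_i\in\Gamma_{m-m_i}$.
\item $\Gamma_m\neq0$ for infinitely many $m>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p$. Let $\mathcal E\subset\Omega^p_X$ be the smallest saturated subsheaf such that, for all $m\geq0$, every global section of $\Omega_X^p\otimes mL$ lies in $\mathcal E\otimes mL$. If its rank $r$ is positive, choose such sections $\beta_1,\dots,\beta_r$ that form a basis at the generic point. The divisor of $\beta_1\wedge\dots\wedge\beta_r$, as a section of $\det\mathcal E+(\sum m_i)L$, is subordinate by Proposition \ref{prop:known}(2). Let $D_0$ be the sum of these divisors over all $p$. Then (1) is Cramer's rule.

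The polynomial $\chi(X,mL)$ equals $1$ at $m=0$. So for every large $m$ some $H^q(X,mL)$ is nonzero. Proposition \ref{prop:known}(1) gives a nonzero form with values in $(m+1)L$, and (2) follows from (1).
\end{proof}

\subsection{The decomposition}
Fix $m_0>0$ and $0\neq\sigma\in\Gamma_{m_0}$, and put $\Delta_0=\frac1{m_0}\Div\sigma$. A prime divisor of $Y$ either dominates $Z$, in which case it is \emph{horizontal}, or maps onto a prime divisor $\Sigma$ of $Z$. Define
\[
 P:=\sum_\Sigma\Bigl(\min_{f(D)=\Sigma}\frac{\ord_D\pi^*\Delta_0}{\ord_Df^*\Sigma}\Bigr)\Sigma,
 \qquad G:=\pi^*\Delta_0-f^*P.
\]
Thus $\pi^*L\sim_\Q f^*P+G$. The non-horizontal coefficients of $G$ are nonnegative, and over each $\Sigma$ there is a prime divisor $D_\Sigma$ with $\ord_{D_\Sigma}G=0$. We call $m>0$ \emph{divisible} if $m_0\mid m$ and $mP$ is integral.

\begin{proposition}\label{prop:decomposition}
The divisor $G$ is effective, and there are effective divisors $D_1$ and $Q$ on $Z$ such that:
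\begin{enumerate}
\item $\pi^*\Div\gamma\geq mG-f^*D_1$ for all $m>0$ and $0\neq\gamma\in\Gamma_m$;
\item $f_*\calO_Y(mG)=\calO_Z$ and $f_*\calO_Y(R+mG)=\calO_Z(Q)$ for all large divisible $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0\neq\gamma\in\Gamma_m$. The poles of the function $\gamma^{m_0}/\sigma^m$ are bounded by $m_0D_0+m(\Div\sigma+D_0)$, which is subordinate. So this function lies in $\calK$, and
\[
 \pi^*\Div\gamma=mG+f^*D_\gamma\geq-\pi^*D_0
\]
for a $\Q$-divisor $D_\gamma$ on $Z$. Letting $m\to\infty$ shows that the horizontal coefficients of $G$ are nonnegative. Taking the order along each $D_\Sigma$ gives $D_\gamma\geq-D_1$, where $D_1=\sum_\Sigma(\ord_{D_\Sigma}\pi^*D_0)\Sigma$. This proves (1).

A section of $f_*\calO_Y(R+mG)$ over a Zariski open set is a rational function whose poles on $X$ are bounded by $m\pi_*G+\pi_*f^*D$, for some divisor $D$ on $Z$. This bound is subordinate, because $\pi_*G=\Delta_0-\pi_*f^*P$. Hence the function lies in $\calK$. It follows that $f_*\calO_Y(R+mG)=\calO_Z(Q_m)$, where
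\[
 \ord_\Sigma Q_m=\min_{f(D)=\Sigma}\Bigl\lfloor\frac{\ord_D(R+mG)}{\ord_Df^*\Sigma}\Bigr\rfloor .
\]
These numbers are nonnegative, increase with $m$, and are at most $\ord_{D_\Sigma}R$. So $Q_m$ is eventually a fixed divisor $Q$. The same computation without $R$ gives $f_*\calO_Y(mG)=\calO_Z$.
\end{proof}

Since $R$ is effective and exceptional, part (2) gives, for large divisible $m$,
\begin{equation}\label{eq:saturation}
 H^0(Z,mP+Q)=H^0(Y,R+m\pi^*L)=H^0(X,mL)=H^0(Z,mP).
\end{equation}

\section{The moving part}\label{sec:moving}

\begin{proposition}\label{prop:semiample}
The divisor $P$ is semiample. Consequently $|j\pi^*L|=f^*|jP|+jG$ with $|jP|$ free for some $j>0$, and $\bigoplus_mH^0(X,mL)$ is finitely generated.
\end{proposition}

\begin{proof}
We may assume $d=\dim Z>0$. Let $\omega_H\in c_1(H)$ be a K\"ahler form, and let $m$ be large and divisible.

\smallskip
\noindent\textbf{Step 1:} \emph{The line bundle $M_m=mP+Q-K_Z$ has a singular metric with trivial multiplier ideal and curvature at least $\epsilon\omega_H$, for some rational $\epsilon>0$.}

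Let $\widetilde Y\to Y$ be a resolution, with induced maps $\tilde\pi$ and $\tilde f$. Since $Y$ has rational singularities, Proposition \ref{prop:decomposition}(2) gives
\[
 \tilde f_*\calO\bigl(K_{\widetilde Y/Z}+(m+1)\tilde\pi^*L\bigr)\simeq\calO_Z(M_m).
\]
By \eqref{eq:dominate}, $\tilde\pi^*L$ has a singular weight $\phi'$ with $dd^c\phi'\geq\frac1k\tilde f^*\omega_H$. Choose a rational $\delta\in(0,1)$ so small that $e^{-\delta\phi'}$ is locally integrable. The weight
\[
 \varphi=(m+1-\delta)\tilde\pi^*\phi+\delta\phi'
\]
has trivial multiplier ideal and satisfies $dd^c\varphi\geq\epsilon\tilde f^*\omega_H$, with $\epsilon=\delta/k$.

The fiberwise $L^2$ metric on a direct image of this kind has nonnegative curvature whenever the weight is plurisubharmonic \cite{PT}, \cite[Theorem 21.1]{HPS}. Apply this locally on $Z$ to $\varphi$ minus the pullback of a potential of $\epsilon\omega_H$. We find that the $L^2$ metric $e^{-\psi}$ on $M_m$ has $dd^c\psi\geq\epsilon\omega_H$. A local generator of $K_Z+M_m$ is a holomorphic twisted top form on $\widetilde Y$, and is locally square integrable against $e^{-\varphi}$. By Fubini's theorem $e^{-\psi}$ is locally integrable.

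\smallskip
\noindent\textbf{Step 2:} \emph{$P$ is nef.}

Nadel vanishing gives $H^q(Z,mP+Q+iH)=0$ for $q>0$ and $i\geq0$. By Castelnuovo--Mumford regularity, $mP+Q+dH$ is globally generated. Now let $m\to\infty$.

\smallskip
\noindent\textbf{Step 3:} \emph{$P$ is semiample.}

Fix $m$, and let $\psi'$ be the plurisubharmonic weight induced by $\psi$ on $M_m-\epsilon H$. For $l>0$ with $l\epsilon$ integral, the argument of Step 2 shows that
\[
 \calO\bigl(l(M_m-\epsilon H)+K_Z+(d+1)H\bigr)\otimes\calJ(l\psi')
\]
is globally generated. If $g_i$ are local generators of $\calJ(l\psi')$, then $\psi'\leq\frac1l\log\sum|g_i|^2+O(1)$ by Demailly's approximation theorem \cite{Dem}. Take $l$ large, and let $lB$ be the divisor of a general section of this sheaf. Then $(Z,B)$ is klt, and
\[
 mP-(K_Z+B-Q)=M_m-B\sim_\Q\epsilon H-\tfrac1l\bigl(K_Z+(d+1)H\bigr)
\]
is ample.

We now use the following form of the basepoint-free theorem \cite[Theorem 2.1]{Fujino}. Let $(Z,\Theta)$ be sub-klt, and let $D$ be a nef Cartier divisor with $D-K_Z-\Theta$ ample. Let $\calJ(\Theta)$ be the fractional multiplier ideal. If $H^0(Z,\calO(iD)\otimes\calJ(\Theta))\subset H^0(Z,iD)$ for all large $i$, then $D$ is semiample.

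Take $\Theta=B-Q$ and $D=mP$. Then $\calJ(\Theta)=\calO_Z(Q)$, and the required inclusion is \eqref{eq:saturation}. So $P$ is semiample. The remaining assertions follow from \eqref{eq:saturation}, since a section ring is finitely generated as soon as one of its Veronese subrings is.
\end{proof}

\section{Log canonical complements}\label{sec:lc}

\subsection{The key proposition}
\begin{proposition}\label{prop:lc}
A rationally connected projective manifold $X$ with $-K_X$ semipositive has an lc complement.
\end{proposition}

\begin{proof}
Take $j$ as in Proposition \ref{prop:semiample}. Let $s$ be a general section of $jL$, and put $\Delta=\frac1j\Div s$. Suppose that the log canonical threshold $c$ of $(X,\Delta)$ is less than $1$. The multiplier ideal $\calJ=\calJ(c\Delta)$ defines a nonempty subscheme $V$.

Let $B=\pi(\Supp G)$ be the base locus of $|jL|$, with its reduced structure. Choose the resolution $\widetilde Y$ so that the pullback $\widetilde G$ of $G$ and the divisor $\widetilde R=K_{\widetilde Y/X}$ together have simple normal crossing support. The moving part of $\tilde\pi^*\Div s$ is smooth and transverse to this support. Since $c/j<1$ and $(X,c\Delta)$ is lc,
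\[
 \calJ=\tilde\pi_*\calO\bigl(\widetilde R-\lfloor c\widetilde G\rfloor\bigr)\supset\tilde\pi_*\calO(-\widetilde G_{\mathrm{red}}).
\]
Hence $V$ is a subscheme of $B$. In particular $s$ is a section of $\calO(jL)\otimes\calJ$.

For $m\geq0$, give $(m+1)L$ the weight $(m+1-c)\phi+\frac cj\log|s|^2$. Its multiplier ideal is $\calJ$. Because $c<1$, Proposition \ref{prop:known}(3) applies, even for $m=0$. It says that the composition
\[
 H^q(X,\calO(mL)\otimes\calJ)\longrightarrow H^q(X,mL)\xrightarrow{\ s\ }H^q(X,\calO((m+j)L)\otimes\calJ)
\]
is injective. So the first arrow is injective for all $q$, and therefore
\begin{equation}\label{eq:onto}
 H^q(X,mL)\longrightarrow H^q(V,mL|_V)\quad\text{is surjective for all }q,m\geq0.
\end{equation}
We have $H^q(X,\calO_X)=0$ for $q>0$. The case $m=0$ thus gives $\chi(V,\calO_V)=1$.

Now let $m$ be large, and let $\alpha\in H^0(X,\Omega_X^{n-q}\otimes(m+1)L)$. Write $\alpha=\sum\gamma_i\beta_i$ as in Lemma \ref{lem:forms}. By Proposition \ref{prop:decomposition}(1), each $\tilde\pi^*\gamma_i$ has positive order along every component of $\widetilde G$. So $\alpha$, as a section of a vector bundle on $X$, vanishes on $B$, and hence on $V$. For a coherent sheaf $\mathcal G$, the cup product
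\[
 [\omega]^q:H^0(X,\Omega_X^{n-q}\otimes\mathcal G)\longrightarrow H^q(X,K_X\otimes\mathcal G)
\]
is functorial in $\mathcal G$. Thus $[\omega]^q\cup\alpha$ restricts to zero on $V$. By Proposition \ref{prop:known}(1), the map \eqref{eq:onto} is zero.

It follows that $\chi(V,mL|_V)=0$ for all large $m$. This is a polynomial in $m$ with value $1$ at $m=0$, a contradiction.
\end{proof}

\subsection{Torus actions}
\begin{lemma}\label{lem:torus}
Let an algebraic torus $T$ act faithfully on a projective manifold $W$. If $W$ has an lc complement, then it has one defined by a section that is invariant under the natural action of $T$.
\end{lemma}

\begin{proof}
Suppose that the given complement comes from $|-mK_W|$. Choose a basis $s_i$ of $H^0(W,-mK_W)$ of eigenvectors, with weights $\lambda_i$. Let $A(v)$ denote the log discrepancy of a divisorial valuation $v$. By hypothesis,
\begin{equation}\label{eq:lcval}
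 \max_i\bigl(mA(v)-v(s_i)\bigr)\geq0\quad\text{for all }v.
\end{equation}
Consider the rational polytope $\Pi=\{(c_i):c_i\geq0,\ \sum c_i=1,\ \sum c_i\lambda_i=0\}$.

The manifold $W$ is equivariantly birational to a product $W_0\times T$. Let $z_1,\dots,z_r$ be coordinates on $T$. An invariant divisorial valuation has the form
\[
 v_{\mu,\xi}\Bigl(\sum g_\lambda z^\lambda\Bigr)=\min_\lambda\bigl(\mu(g_\lambda)+\langle\lambda,\xi\rangle\bigr),
\]
where $\mu$ is a trivial or $\Q$-valued divisorial valuation of $\C(W_0)$ and $\xi\in\Q^r$. Conversely, each such $v_{\mu,\xi}$ is divisorial or trivial. We can write
\[
 s_i^{-1}=z^{-\lambda_i}\,\eta_i\otimes(d\log z_1\wedge\dots\wedge d\log z_r)^{\otimes m},
\]
with $\eta_i$ a rational $m$-canonical form on $W_0$. Hence
\[
 mA(v_{\mu,\xi})-v_{\mu,\xi}(s_i)=a_i(\mu)-\langle\lambda_i,\xi\rangle
\]
for numbers $a_i(\mu)$ independent of $\xi$.

Fix $\mu$. By \eqref{eq:lcval} and continuity, $\max_i(a_i(\mu)-\langle\lambda_i,\xi\rangle)\geq0$ for all $\xi\in\R^r$. By linear programming duality, $\Pi$ is nonempty and has a vertex $c$ with $\sum c_ia_i(\mu)\geq0$. For this vertex, $\sum c_iv(s_i)\leq mA(v)$ whenever $v=v_{\mu,\xi}$.

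Let $d$ be a common denominator of the vertices of $\Pi$. The sections $\prod s_i^{dc_i}$ of $-mdK_W$ attached to the vertices are invariant. We have shown that their base ideal has order at most $mdA(v)$ at every invariant $v$. An equivariant log resolution of this ideal involves only invariant divisors. By Bertini's theorem, a general linear combination of these sections defines an lc complement.
\end{proof}

\section{Convergence of formal sections}\label{sec:convergence}

Let $B$ be a compact analytic subset of a complex manifold, defined by an ideal $\mathcal I$, and let $\mathcal U$ be a line bundle near $B$. A \emph{formal section} along $B$ is an element of $\varprojlim_jH^0(B,\mathcal U/\mathcal I^j\mathcal U)$. It \emph{converges at} $p\in B$ if its Taylor series at $p$ converges. It \emph{converges} if it comes from a holomorphic section on a neighborhood of $B$.

\begin{proposition}\label{prop:convergence}
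Let $X$ be a projective manifold and $B\subsetneq X$ a connected closed algebraic subset. Let $M$ be a line bundle on $X$, let $N$ be a unitary flat line bundle near $B$, and let $\hat u$ be a formal section of $M\otimes N$ along $B$. Let $(F_t)_{t\in\PP^1}$ be a pencil without fixed components whose general member is smooth and meets $B$. If $\hat u|_{F_t}$ converges for general $t$, then $\hat u$ converges.
\end{proposition}

\begin{proof}
Holomorphic sections descend under proper birational morphisms of manifolds. After blowing up, we may therefore assume that $B$ is a connected simple normal crossing divisor and that $t:X\to\PP^1$ is a morphism.

\smallskip
\noindent\textbf{Step 1:} Let $E$ be a component of $B$. Choose rational functions $y,x_2,\dots,x_n$ that are local coordinates at the general point of $E$, with $y|_E=0$. Choose a rational section $e$ of $M$ that is a frame there. In these coordinates,
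\[
 \hat u=\Bigl(\sum_{j\geq0}g_jy^j\Bigr)e,\qquad g_j=\frac1{j!}\,\partial_y^j(\hat u/e)\big|_E,
\]
where $\partial_y$ acts through the flat connection of $N$. We claim that \emph{if $\sup_{j\geq1}|g_j|^{1/j}$ is finite on a subset of $E$ of positive measure, then $\hat u$ converges at every point of $E$.}

Choose an effective divisor $\Sigma$, not containing $E$, outside of which $(y,x)$ are local coordinates and $e$ is a frame. Enlarge it to bound the poles of $e^{-1}$ and of the rational vector field $\partial_y$. Then $\partial_y$ maps $N(k\Sigma)$ to $N((k+2)\Sigma)$. Hence
\[
 g_j\in H^0\bigl(E,N((2j+1)\Sigma)|_E\bigr).
\]
Give $N$ its flat metric and $\calO(\Sigma)$ a smooth metric with curvature $\theta$. For $g_j\neq0$, the function $\varphi_j=\frac1{2j+1}\log\|g_j\|^2$ is $\theta$-plurisubharmonic on the compact manifold $E$. So the integrals $\int_E(\sup_E\varphi_j-\varphi_j)\,dV$ are bounded independently of $j$.

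By hypothesis, the $\varphi_j$ have a common upper bound on some set of positive measure. They therefore have a common upper bound on $E$. This proves convergence at all points of $E\setminus\Sigma$.

Let $p\in E\cap\Sigma$. In holomorphic coordinates $(y',x')$ near $p$ with $E=\{y'=0\}$, write $\hat u=\sum u_j(x')y'^j$. The $u_j$ are holomorphic on a fixed polydisc. Choose a small disc in $E$, centered at $p$, whose boundary avoids $\Sigma$. Near this boundary we have $|u_j|\leq C^{j+1}$. The maximum principle on the disc and its small translates gives the same bound near $p$. The claim follows.

\smallskip
\noindent\textbf{Step 2:} Some component $E$ of $B$ dominates $\PP^1$. For this component take $x_n=t$, so that the integral curves of $\partial_y$ lie in members of the pencil. The hypothesis of the claim then holds at the general point of $E$. Thus $\hat u$ converges at every point of $E$.

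Suppose that $\hat u$ converges at a point $p$ of some component $E'$, with sum $u$. By the identity theorem, $u$ and $\hat u$ have the same coefficients along $E'$ near $p$. So $\hat u$ converges on an open subset of $E'$, and by the claim at every point of $E'$. Since $B$ is connected, $\hat u$ converges at every point of $B$. The local sums have the same germs along $B$, so they glue on a neighborhood.
\end{proof}

\section{Rationally connected threefolds}\label{sec:threefolds}

Here $X$ is a rationally connected projective threefold and $L=-K_X$. Semipositivity is not assumed. If $C$ is an elliptic curve or a cycle, then
\begin{equation}\label{eq:acyclic}
 H^0(C,N)=H^1(C,N)=0\qquad\text{for every nontrivial }N\in\Pic^0(C).
\end{equation}
We need two facts about a smooth projective surface $F$ that contains such a curve $C\in|-K_F|$, with $\calO_C(C)\in\Pic^0(C)$.
\begin{enumerate}
\item[(S1)] If $\calO_C(C)$ is unitary flat, then $\calO_F(C)$ is unitary flat near $C$.
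\item[(S2)] If $F$ is rational and $\calO_C(C)$ is torsion, then a multiple of $C$ moves.
\end{enumerate}
For smooth $C$, (S1) is \cite[Theorem 1.1]{CFSTZ}. If $C$ is a cycle, then $F$ is rational, and (S1) is the result of \cite{Koike} in the form proved in \cite[Proposition 6.2]{CFSTZ}. That proposition also contains (S2).

\subsection{The anticanonical pencil}
\begin{proposition}\label{prop:structure}
Suppose that $L$ is nef but not semiample, and that $X$ has an lc complement. Then, after finitely many flops, $X$ is as in case \textup{(B)} or \textup{(C)} of Theorem \ref{thm:threefolds}, with ``unitary flat'' replaced by ``in $\Pic^0$''. In the first case no flop is needed. In the second, $N$ is unitary flat as soon as its restriction to one fiber is.
\end{proposition}

\begin{proof}
By \cite[Theorem 2.1 and Corollary 2.4]{BP}, see also \cite[\S1]{Xie1}, $L$ has numerical dimension $2$ and Iitaka dimension $1$. Riemann--Roch and Kawamata--Viehweg vanishing give $h^0(X,L)\geq\chi(X,L)=3$.

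The ratios of sections of multiples of $L$ lie in a field $\C(t)$ that is algebraically closed in $\C(X)$. Let $(F_t)$ be the corresponding pencil, $F$ its general member, and $\Gamma$ its base scheme, which is empty or a curve. Then
\[
 L\sim A+kF,\qquad k\geq2,
\]
where $A$ is the fixed part of $|L|$. Moreover,
\begin{equation}\label{eq:field}
 \text{a rational function with poles only on $A$ and on members of the pencil lies in }\C(t).
\end{equation}
The cycles $A\cdot F$ and $F^2=[\Gamma]$ are effective, and $L$ is nef. So $L^3=0$ gives
\begin{equation}\label{eq:numbers}
 L^2\cdot A=L^2\cdot F=0,\qquad L\cdot A\cdot F=L\cdot\Gamma=0.
\end{equation}

\noindent\textbf{Step 1:} \emph{We may assume that $F$ is nef.}

This is clear if $A=0$. An $F$-negative curve lies in $\Gamma$, so it is $L$-trivial. If there is one, the face $L^\perp$ of the cone of curves has an $F$-negative extremal ray. This ray is negative for the klt pair $(X,\epsilon F)$, and its contraction is small. The flop exists and is smooth, and a sequence of such flops terminates \cite[Chapter 6]{KM}. Flops preserve all our hypotheses.

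\smallskip
\noindent\textbf{Step 2:} \emph{We have $k=2$, and $(X,A+F_t+F_{t'})$ is lc for all $t\neq t'$.}

Let $\pi:Y\to X$ be a log resolution of $A$ and the pencil, with $f:Y\to\PP^1$ and fibers $S_t$. Define $\Theta$ by
\[
 K_Y+\Theta+kS_t=\pi^*(K_X+A+kF_t).
\]
An lc complement differs from $A+kF_t$ by a rational multiple of the divisor of a function in $\C(t)$. So the horizontal coefficients of $\Theta$ are at most $1$. The negative part $\Theta^-$ is $\pi$-exceptional, so $f_*\calO_Y(\Theta^-)$ has rank one by \eqref{eq:field}. Thus $f:(Y,\Theta)\to\PP^1$ is an lc-trivial fibration.

Let $c_t$ be the largest $c$ for which $(Y,\Theta+cS_t)$ is sub-lc near $S_t$. The canonical bundle formula reads
\[
 -k=-2+\sum_t(1-c_t)+\deg M,
\]
where the moduli part satisfies $\deg M\geq0$ \cite[Theorem 3.6]{FG}. Each $S_t$ has a non-exceptional component, on which the coefficient of $\Theta$ is nonnegative. Hence $c_t\leq1$. Since $k\geq2$, we conclude that $k=2$ and that $c_t=1$ for every $t$.

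\smallskip
\noindent\textbf{Step 3:} \emph{The curves $C_t=F_t\cap(A+F_{t'})$.}

By Step 2, the divisor $A+F_t+F_{t'}$ is reduced. Its multiplicity is at most $2$ along curves and at most $3$ at points. So at each point of $C_t$, one of $F_t$ and $A+F_{t'}$ is smooth. By adjunction, $C_t$ is an lc curve on that smooth surface. It is therefore nodal, and its dualizing sheaf is trivial.

No component $\ell$ of $\Gamma$ lies in $A$, and $A\cdot\ell=-2F\cdot\ell\leq0$. Hence $\Gamma\cap A=\varnothing$. The curves $C_t$ are thus the fibers of a flat family
\[
 f:(\Gamma\times\PP^1)\sqcup A\longrightarrow\PP^1
\]
whose relative dualizing sheaf is trivial. The family is nonempty because $L^2\not\equiv0$.

Let $E$ be a connected component of its total space. The fibers are reduced, so the Stein factorization of $f|_E$ is \'etale over $\PP^1$. Hence the fibers $E_t$ are connected. Duality gives $R^1f_*\calO_E\simeq\calO_{\PP^1}$. Consequently $\chi(\calO_E)=0$, and $H^1(E,\calO_E)\to H^1(E_t,\calO_{E_t})$ is an isomorphism. Therefore
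\begin{equation}\label{eq:isogeny}
 \Pic^0(E)\longrightarrow\Pic^0(E_t)\quad\text{is an isogeny for every }t.
\end{equation}

\noindent\textbf{Step 4:} \emph{The general member $F$ is a smooth rational surface.}

All members are smooth at the smooth points of $\Gamma$, and at most one is singular at each node. So $F=F_t$ is smooth for general $t$. It is birationally ruled, because $C_t\in|-K_F|$.

Suppose that the base of the ruling has positive genus. Some component of $C_t$ dominates this base, so it is a smooth elliptic curve $E_t$, and the base is elliptic. By \eqref{eq:isogeny}, $E$ is smooth and has an Albanese map to an elliptic curve $C'$ that is nonconstant on $E_t$. Send a general point of $F_t$ to the sum in $C'$ of the images of the points where its ruling meets $E_t$. This defines a nonconstant rational map $X\dashrightarrow C'$, which contradicts rational connectedness.

So $F$ is rational, and $H^1(F,K_F)=0$ shows that $C_t$ is connected. Hence either $A=0$, or $\Gamma=\varnothing$ and $E=A$. By \eqref{eq:numbers}, $L|_{C_t}\in\Pic^0(C_t)$ for all $t$. It is non-torsion for general $t$, since otherwise (S2) would contradict \eqref{eq:field}. If $A=0$, the proof is complete.

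\smallskip
\noindent\textbf{Step 5:} \emph{The case $E=A$.}

Fix $t_0$. By \eqref{eq:isogeny} there is $N\in\Pic^0(E)$ such that $M=L|_E\otimes N^{-1}$ is trivial on $E_{t_0}$. Riemann--Roch and \eqref{eq:numbers} give
\[
 \chi(E,M)=\chi(\calO_E)+\tfrac12\,L\cdot(L+2F)\cdot E=0.
\]
If $M$ were nontrivial on the general fiber, then $f_*M=0$ and $R^1f_*M$ would be a nonzero torsion sheaf, by \eqref{eq:acyclic}. This would give $\chi(E,M)<0$. So $M$ is trivial on the general fiber, and by semicontinuity and \eqref{eq:acyclic} on every fiber. Thus $M\simeq f^*\calO(a)$, and $a\geq0$ because $L$ is nef. By \eqref{eq:isogeny}, $N$ is non-torsion on every fiber.

Finally, suppose that $N$ is unitary flat on one fiber. By \eqref{eq:isogeny}, $N$ lies in the maximal compact subgroup of $\Pic^0(E)$, which is the closure of the torsion. The image of $H^1(E,U(1))$ in $\Pic(E)$ is compact and contains the torsion. So it contains $N$.
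\end{proof}

\subsection{Construction of the metrics}
Say that $L$ is \emph{generated up to a flat twist} if there is a unitary flat line bundle $N$, on a neighborhood $U$ of $\Bs|L|$, such that $L\otimes N$ is generated on $U$ by finitely many sections.

\begin{lemma}\label{lem:flop}
If $L$ is generated up to a flat twist, then it is semipositive. Generation up to a flat twist is invariant under flops, and so is condition \textup{(c)} of Theorem \ref{thm:criterion}.
\end{lemma}

\begin{proof}
Let $s_i$ be a basis of $H^0(X,L)$, and let $\sigma_j$ generate $L\otimes N$ on $U$. Then $\phi_1=\log\sum|s_i|^2$ and $\phi_2=\log\sum|\sigma_j|^2$ are pl\-uri\-sub\-har\-monic weights on $L$, because $N$ is unitary flat. The first is smooth off $\Bs|L|$, and the second is smooth on $U$. Choose an open set $U'$ with $\Bs|L|\subset U'\Subset U$, and a constant $b$ with $\phi_1+b>\phi_2+1$ near $\partial U'$. Take a regularized maximum of $\phi_1+b$ and $\phi_2$ on $U'$, and take $\phi_1+b$ elsewhere. This is a smooth semipositive metric.

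In a flop $X\to\overline X\leftarrow X^+$, both anticanonical bundles and their base loci are pulled back from $\overline X$. The fibers are trees of rational curves, so they are simply connected. After shrinking $U$, the bundle $N$ and the sections $\sigma_j$ therefore descend to $\overline X$. We then pull them back to $X^+$.

Given a map from a cycle to $X^+$, project it to $\overline X$ and lift the normalization of each component to $X$. Consecutive lifts end in the same fiber, and can be joined there by a chain of rational curves. This gives a cycle in $X$ with the same period.
\end{proof}

\begin{proposition}\label{prop:metric}
In cases \textup{(B)} and \textup{(C)} of Theorem \ref{thm:threefolds}, $L$ is semipositive.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:flop}, we may perform the flops, and it suffices to show that $L$ is generated up to a flat twist. In case (B) put
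\[
 B=C,\qquad M=\calO_X(F),\qquad N=\calO_C(F).
\]
In case (C) put $B=E$ and $M=L-aF$. In both cases $B$ is connected and contains $\Bs|L|$. Extend $N$ as a unitary flat bundle to a neighborhood that retracts onto $B$. Then $\mathcal U=M\otimes N^{-1}$ is trivial on $B$.

Let $\mathcal I$ be the ideal of $B$, and let $j\geq1$. In case (B), $\mathcal I^j/\mathcal I^{j+1}$ is a direct sum of copies of $N^{-j}$. In case (C) it is $N^{-j}\otimes f^*\calO(j(2-a))$. By \eqref{eq:acyclic}, applied fiberwise in the second case, this sheaf has no cohomology. Hence a trivialization of $\mathcal U|_B$ extends to a formal section $\hat u$ of $\mathcal U$ along $B$.

The general member $F$ of the pencil is smooth, as in Step 4 above. The curve $C=B\cap F$ is anticanonical on $F$, and $M|_F\simeq\calO_F(C)$. By (S1), $M|_F$ is unitary flat near $C$. The unitary flat structure of a line bundle on $C$ is unique, so $\mathcal U|_F$ is trivial near $C$. Since $H^0(C,N^{-j})=0$ for $j\geq1$, a formal trivialization of $\mathcal U|_F$ is unique up to a constant. Therefore $\hat u|_F$ converges.

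By Proposition \ref{prop:convergence}, $\hat u$ converges to a section $u$ that has no zeros near $B$. In case (B), $u^2$ generates $L\otimes N^{-2}$. In case (C), the sections $u\cdot f^*h$ with $h\in H^0(\PP^1,\calO(a))$ generate $L\otimes N^{-1}$.
\end{proof}

\section{Completion of the proof}

Semipositivity, semiampleness and the existence of an lc complement are all preserved by finite \'etale covers, in both directions. To descend a metric or a complement, average over the sheets.

\subsection{Proof of Theorem \ref{thm:complement}}
By the structure theorem of \cite{CDP}, $X$ has a finite \'etale Galois cover
\begin{equation}\label{eq:cover}
 X'=\bigl((\C^q\times W)/\Lambda\bigr)\times Y_0 .
\end{equation}
Here $Y_0$ is simply connected with trivial canonical bundle, and $W$ is rationally connected with $-K_W$ semipositive. The lattice $\Lambda$ acts by translations on $\C^q$ and by holomorphic isometries on $W$. After shrinking $\Lambda$, the closure of its image in $\Aut(W)$ is a compact torus, whose Zariski closure is an algebraic torus $T$.

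A section of $-mK_{X'}$ is a $\Lambda$-equivariant holomorphic map from $\C^q$ to $H^0(W,-mK_W)$. Such a map is bounded, hence constant. So
\begin{equation}\label{eq:invariants}
 H^0(X',-mK_{X'})=H^0(W,-mK_W)^T.
\end{equation}
By Proposition \ref{prop:lc} and Lemma \ref{lem:torus}, $X'$ has an lc complement, and hence so does $X$. The anticanonical ring of $W$ is finitely generated by Proposition \ref{prop:semiample}. That of $X$ is obtained from it by taking invariants under $T$ and then under a finite group. It is therefore finitely generated. \qed

\medskip
This also proves the first half of Theorem \ref{thm:criterion}, since (a) and (c) are elementary. For (c), the pulled-back metric has nonnegative curvature of total mass zero on each component of $C$. So it is flat, and the holonomy around the cycle preserves norms.

\subsection{Proof of Theorem \ref{thm:threefolds}}
Semipositivity is clear in case (A). In cases (B) and (C) it is Proposition \ref{prop:metric}. In case (D), average a semipositive metric on $-K_W$ over the compact torus. The result descends to $(\C^q\times W)/\Lambda$.

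Conversely, suppose that $-K_X$ is semipositive but not semiample. If $X$ is rationally connected, then (a)--(c) hold by the previous subsection. Proposition \ref{prop:structure} applies. Condition (c), which survives the flops by Lemma \ref{lem:flop}, shows that the bundles in $\Pic^0$ that occur there are unitary flat. So we are in case (B) or (C).

If $X$ is not rationally connected, consider the cover \eqref{eq:cover}. Then $\dim W$ is $1$ or $2$. The factor $Y_0$ is a point, since otherwise $X'$ would be the product of $\PP^1$ and a K3 surface. If $T$ is trivial, then $-K_W$ is not semiample. So we are in case (D).

It remains to see that the classes are disjoint. In (B) and (C), $-K_X$ is of degree zero and non-torsion on a curve, so it is not semiample. The system $|-K_X|$ has no fixed component in (B), whereas $E$ is fixed in (C). In (D), $X$ is not rationally connected. If $\rho$ has infinite image, then a one-parameter subgroup of $T$ has an attracting fixed component in $W$, along which it acts nontrivially on $-K_W$. All the sections \eqref{eq:invariants} vanish there. If $\rho$ has finite image, a further cover is a product with $W$. In neither case is $-K_X$ semiample. \qed

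\subsection{Proof of Theorem \ref{thm:criterion}}
Assume (a)--(c), and suppose first that $X$ is rationally connected of dimension at most three. We may assume that $-K_X$ is not semiample. For threefolds, apply Proposition \ref{prop:structure}, Lemma \ref{lem:flop} and Proposition \ref{prop:metric} as above. For surfaces, $K_X^2=0$ and the only complement is an anticanonical curve $C$. It is connected, and it is nodal by (b). Its normal bundle is unitary flat by (c). So \cite[Proposition 6.2]{CFSTZ} applies.

In general, (a) implies that the maximal rationally connected fibration of $X$ is a locally constant fiber bundle over a manifold with $c_1=0$ \cite{CH,MW,MWWZ}. Let $W$ be its fiber. The monodromy preserves a K\"ahler class on $W$, so a subgroup of finite index acts through $\Aut^0(W)$. By the Beauville--Bogomolov decomposition, $X$ has a finite \'etale cover $X'$ of the form \eqref{eq:cover}. This time $\Lambda$ acts on $W$ through a connected commutative linear algebraic group $T\times U$, with $T$ a torus and $U$ unipotent.

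Write this action as $\lambda\mapsto\exp\ell(\lambda)$, where $\ell:\C^q\to\operatorname{Lie}(T\times U)$ is $\R$-linear. Adding a $\C$-linear map to $\ell$ does not change $X'$. So we may assume that $\ell=\ell_T+\ell_U$, where $\exp\ell_T$ takes values in the maximal compact subgroup of $T$ and $\ell_U$ is antilinear.

An lc complement of $X'$ is given by an equivariant holomorphic map $\sigma:\C^q\to H^0(W,-mK_W)$. The map $z\mapsto\exp(-\ell_U(z))\sigma(z)$ is bounded. Hence $\sigma$ is a polynomial, and this map is a bounded polynomial in $z$ and $\bar z$, so it is a constant $w$. Then $\sigma(z)=\exp(\ell_U(z))w$ is both holomorphic and antiholomorphic. Thus $\sigma\equiv w$, and $w$ is fixed by $\exp\ell_U(\C^q)$ and defines an lc complement of $W$.

If $\ell_U\neq0$, then $w$ is invariant under a nontrivial action of $(\C,+)$. In an equivariant birational model $W_0\times\C$, we have $w^{-1}=\eta\otimes(dx)^{\otimes m}$ with $\eta$ a form on $W_0$. This has a pole of order $2m$ along $x=\infty$, which contradicts log canonicity. So $\ell_U=0$, and $\Lambda$ acts through a compact torus.

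The fiber $W$ satisfies (a)--(c) and has dimension at most three, so $-K_W$ is semipositive. Averaging over the compact torus gives a semipositive metric on $-K_{X'}$, and hence on $-K_X$. \qed

\end{document}
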